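\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\vep}{\varepsilon}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Global Minimizers of a \\ Multi-Phase Isoperimetric Problem in a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $q\le n+1$ immiscible phases of prescribed volumes filling a ball in $\R^n$. The energy is the area of the interfaces plus a wetting term on the wall. We prove that, for all volumes, the minimizer is unique up to rotation and is a M\"obius image of a simplicial partition. The same holds in every spherical cap. In particular we find the least-area way to cut a three-dimensional ball into three or four pieces of arbitrary volumes. Previously the answer was known for two phases, and for three phases in the planar disk. The energy of the candidate minimizer has no usable formula, and is handled through its first two derivatives in the volumes. The main difficulty is the fixed wall, which calls for a new sharp inequality for the first moments of a partition of a cap.
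\end{abstract}

\section{Introduction}

When several immiscible liquids are sealed in a spherical vessel, each keeps its volume, and the interfaces settle where the surface energy is least. The same competition governs a block copolymer melt confined to a small spherical cavity, whose wall may attract some monomers more than others. With two phases the interface is a piece of a sphere. With three or more, the interfaces must meet one another as well as the wall. It is then not clear that they are spherical, or even that each phase stays in one piece.

Let $B$ be the open unit ball of $\R^n$, and fix
\[ n\ge 2,\qquad 2\le q\le n+1,\qquad m:=n-1. \]
A {\it partition} $E=(E_1,\dots,E_q)$ of $B$ consists of disjoint sets of finite perimeter and positive volume which cover $B$. Null sets are ignored. Its energy is
\begin{equation}\label{energy}
\EE(E):=\frac12\sum_{i=1}^q \Per(E_i;B)+\sum_{i=1}^q\sigma_i\,\HH^{m}(\pd^*E_i\cap\pd B),
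\end{equation}
and it is to be minimized under the constraints
\begin{equation}\label{constraint}
|E_i|=v_i,\qquad i=1,\dots,q,
\end{equation}
where $v_i>0$ and $\sum_i v_i=|B|$.

The first term in \eqref{energy} is the total area of the interfaces inside $B$. The second is the wetting energy. Adding a constant to all the $\sigma_i$ changes $\EE$ by a constant, and we assume throughout that
\begin{equation}\label{sigma}
\sum_{i=1}^q\sigma_i=0,\qquad \sum_{i=1}^q\sigma_i^2<\frac12 .
\end{equation}
For $q=2$ this is the usual condition $|\sigma_1-\sigma_2|<1$ of partial wetting. The choice $\sigma=0$ gives the problem of cutting a ball into given volumes with least area.

For $q=2$ the solution of that problem is classical \cite{BS,Alm}, and even the stable capillary surfaces in a ball are classified \cite{WX}. Ca\~nete and Ritor\'e \cite{CR} solved the case $n=2$, $q=3$, $\sigma=0$. To our knowledge no case with $n\ge3$ and $q\ge3$ has been settled. The recent multi-bubble theorems in $\R^n$ and $\Sn$, recalled below, give the result in a hemisphere with $\sigma=0$, by reflection. That argument does not apply in a ball, since reflection in $\pd B$ is not an isometry.

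There is a natural candidate. The conditions $q\le n+1$ and \eqref{sigma} are exactly what is needed to find $a_1,\dots,a_q\in\R^{n+1}$ and a unit vector $e$ outside their span with
\[ \sum_i a_i=0,\qquad |a_i-a_j|=1\quad(i\ne j),\qquad a_i\cdot e=\sigma_i. \]
Divide the hemisphere $\{p\in\Sn: e\cdot p<0\}$ into the cells
\begin{equation}\label{simplicial}
C_i=\{p\in\Sn:\ e\cdot p<0,\ \ a_i\cdot p<a_j\cdot p\ \text{ for all } j\ne i\}.
\end{equation}
We call a partition of a ball, or of a spherical cap, {\it standard} if it is the image of $(C_i)$ under a M\"obius map. Its cells are connected and pairwise adjacent. Its interfaces are pieces of spheres or planes, which meet in threes at $120^\circ$ and meet the wall according to Young's law.

\medskip

Our main results say that these partitions, and no others, are optimal.

\begin{theorem}(The ball)\label{ball}
For every choice of volumes in \eqref{constraint} there is a standard partition of $B$ with these volumes, unique up to orthogonal maps. Every partition with the same volumes which is not standard has strictly larger energy.
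\end{theorem}

\begin{theorem}(Spherical caps)\label{cap}
The same statement holds in any open geodesic ball $D\subset\Sn$ of radius in $(0,\pi)$, with volumes and areas measured on the sphere.
\end{theorem}

For example, take $n=3$, $\sigma=0$ and equal volumes. The least area needed to cut the unit ball into three pieces is $3\pi/2$, attained only by three half-disks at $120^\circ$. For four pieces it is $3\arccos(-1/3)$, attained only by the cone over the edges of a regular tetrahedron. We make no claim for $q\ge n+2$, where standard partitions do not exist.

The energy $I(v)$ of the standard partition with volumes $v$ is known only implicitly. Alama, Bronsard, Lu and Wang \cite{ABLW} meet a similar difficulty with the perimeter of a planar double bubble in their study of triblock copolymers. They never compute that perimeter. They identify its derivative in each mass with a curvature, find the sign of the second derivative for small masses, and test minimality by moving mass between components. In Section~\ref{geometry} we identify the gradient of $I$ with the pressures and its Hessian with the inverse of an explicit matrix, and we estimate $I$ when some phases are vanishingly small.

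To move volume between the phases of an arbitrary partition we change the metric conformally and leave the interfaces in place. This device is due to Lu, Wang, Xia and Zhang \cite{LWXZ}, who used it for clusters in $\Sn$ and $\R^n$. From them we also take the parametrization of the metrics by $\R^{2n}$, the reduction to a moment inequality, and the plan of proving that inequality along a segment of Gram matrices.

Section~\ref{comparison} carries this out in the presence of a wall. The size of the cap becomes a further variable of $I$, and the moments acquire a component along the axis of the cap, which no rotation removes. Theorem~\ref{moment} controls both components sharply. Its proof smooths the cells and the wall together, so that no equation has to be solved on a singular complex. We then compare energies directly near the interfaces. Neither existence nor regularity of minimizers is needed.

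\medskip

Without a container the subject has a long history. The double bubble problem was solved in the plane in \cite{FABHZ} and in $\R^3$ in \cite{HMRR}, and the planar triple bubble problem in \cite{Wi}. Sullivan \cite{SM} conjectured that standard clusters of up to $n+1$ bubbles are optimal in $\R^n$. Milman and Neeman \cite{MN1,MN2} developed a structure theory and treated up to five bubbles, when their number is at most $n$. Wang \cite{Wa} covered any number up to $n$, and proofs including the last case of $n+1$ bubbles appeared in \cite{LWXZ,P1,P2}. None of these theorems is used below.

\section{Geometric Properties of Standard Partitions}\label{geometry}

In this section we study the standard partitions as functions of their volumes. We write $\xi_{ij}=\xi_i-\xi_j$ for $q$-tuples, and $X=\{\xi\in\R^q:\sum_i\xi_i=0\}$.

A {\it quadric} is a function $Q(x)=\frac\alpha2|x|^2+b\cdot x+\zeta$ on $\R^n$. The form
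\begin{equation}\label{form}
[Q,\tilde Q]:=b\cdot\tilde b-\alpha\tilde\zeta-\tilde\alpha\zeta=\nabla Q\cdot\nabla\tilde Q-\alpha\tilde Q-\tilde\alpha Q
\end{equation}
has signature $(n+1,1)$. A M\"obius map $T$ acts by $Q\mapsto (Q\circ T)/|T'|$. It is classical that these actions are exactly the linear isometries of \eqref{form} preserving the cone of nonnegative quadrics.

Put $\omega=\frac12(|x|^2-1)$. Stereographic projection turns the linear functions in \eqref{simplicial} into quadrics with the same inner products; see Appendix A. By Witt's extension theorem, the standard partitions of $B$ are therefore exactly those of the form
\begin{equation}\label{standard}
\begin{gathered}
E_i=\{x\in B: Q_i<Q_j\text{ for all }j\neq i\},\\
\sum_iQ_i=0,\qquad [Q_{ij},Q_{ij}]=1\quad(i\ne j),\qquad [Q_i,\omega]=\sigma_i .
\end{gathered}
\end{equation}
By \eqref{sigma}, the Gram matrix of $Q_1,\dots,Q_{q-1},\omega$ is positive definite. So the solutions of \eqref{standard} form a smooth manifold, which is a single orbit of the M\"obius automorphisms of $B$. In particular, smooth families of standard partitions are generated by smooth families of automorphisms.

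A positive quadric $U$ defines the metric $U^{-2}|dx|^2$. On the interface $\Sigma_{ij}$ between $E_i$ and $E_j$, the vector $\nabla Q_{ij}$ is the Euclidean unit normal pointing out of $E_i$. In the new metric all principal curvatures of $\Sigma_{ij}$ equal $U\alpha_{ij}-\nabla Q_{ij}\cdot\nabla U=\kappa_{ij}$, where
\[ \kappa_i:=-[Q_i,U]. \]
We call $\kappa\in X$ the {\it pressure vector}. In the next three lemmas $U=u_0+u_1|x|^2$ is fixed, with $u_0>0$ and $u_1\ge0$, and volumes and energies refer to its metric. This covers the Euclidean ball and all spherical caps.

\begin{lemma}\label{pressure}
Along any smooth family of standard partitions, $\dot\EE=m\sum_i\kappa_i\dot v_i$.
\end{lemma}

\begin{proof}
The family is generated by a vector field $Y$ tangent to $\pd B$. Apply the first variation formula to each interface and each piece of the wall. At a triple junction the three unit normals $\nabla Q_{ij},\nabla Q_{jk},\nabla Q_{ki}$ sum to zero, so the three conormal terms cancel.

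At the wall, \eqref{form} gives $\nabla Q_{ij}\cdot\nabla\omega=\sigma_{ij}$. The conormal of $\Sigma_{ij}$ thus has component $-\sigma_{ij}$ in the direction along the wall from $E_i$ to $E_j$, and this cancels the variation of the wetting energy. Angles do not depend on $U$. What remains is
\[ m\sum_{i<j}\kappa_{ij}\int_{\Sigma_{ij}}\langle Y,\nu_{ij}\rangle=m\sum_i\kappa_i\dot v_i, \]
where $\nu_{ij}$ is the unit normal in the metric.
\end{proof}

\begin{lemma}\label{curvature}
In a standard partition, $\kappa_{ij}\le C v_i^{-1/n}$ with $C=C(n)$.
\end{lemma}

\begin{proof}
If $\kappa_{ij}>0$, then $E_i$ lies in $\{Q_{ij}<0\}$. This is a geodesic ball of radius at most $1/\kappa_{ij}$ in a space form of nonnegative curvature.
\end{proof}

\begin{lemma}\label{concave}
Up to orthogonal maps, each $\kappa\in X$ is the pressure vector of exactly one standard partition. The map $\kappa\mapsto v$ is a diffeomorphism onto the set of positive vectors whose sum is the volume of $B$. Its differential is $-L$, where $L$ is symmetric and positive definite on $X$.
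\end{lemma}

\begin{proof}
The last condition in \eqref{standard} says that
\[ Q_i=\tfrac{\beta_i}2(|x|^2+1)+b_i\cdot x+\sigma_i\omega. \]
The others say that $\beta\in X$, $\sum_i b_i=0$, and
\[ b_i\cdot b_j=\tfrac12(\delta_{ij}-1/q)-\sigma_i\sigma_j+\beta_i\beta_j . \]
This matrix is positive definite on $X$, and $\dim X\le n$. So each $\beta\in X$ determines the $b_i$ up to an orthogonal map. Since $\kappa=(u_0+u_1)\beta+(u_0-u_1)\sigma$, the first claim follows.

The orthogonal complement of $Q_1,\dots,Q_q,\omega$ contains a quadric $W$ with $[W,W]<0$. Such a quadric has no zeros, and we normalize it by $W>0$ and $-[W,U]=1$. For $\xi\in X$, the variation $\dot Q_i=\xi_iW$ is tangent to the manifold \eqref{standard}. It gives $\dot\kappa=\xi$, and it moves $\Sigma_{ij}$ with Euclidean normal speed $-\xi_{ij}W$. Hence $\dot v=-L\xi$, where
\[ (L\xi)_i=\sum_{j\ne i}\xi_{ij}\int_{\Sigma_{ij}}WU^{-n}\,d\HH^m . \]
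All these integrals are positive, so $L$ is positive definite. Thus $\kappa\mapsto v$ is an injective local diffeomorphism. It is proper by Lemma~\ref{curvature}, and therefore onto.
\end{proof}

We now pass to the unit sphere. Let $v\in(0,\infty)^q$ with $|v|:=\sum_iv_i<|\Sn|$. Denote by $I(v)$ the energy of the standard partition with volumes $v$ of a cap of volume $|v|$. Volumes and energy depend smoothly on the radius of the cap and on $\kappa$, so $I$ is smooth by Lemma~\ref{concave}. We write $I_{ij}$ for its second partial derivatives. Lemmas~\ref{pressure} and~\ref{concave} give
\begin{equation}\label{derivatives}
DI(v)\,\xi=m\,\kappa\cdot\xi,\qquad \sum_{i,j}I_{ij}\xi_i\xi_j=-m\,L^{-1}\xi\cdot\xi\qquad\text{for }\xi\in X .
\end{equation}
In particular, the standard energy is strictly concave under exchange of volume between the phases.

Write $p=(p',p^\circ)\in\R^n\times\R$, let $\BB$ be the open unit ball of $\R^{n+1}$, and take $D=\{p\in\Sn:p^\circ>s\}$. By Appendix A, a standard partition of $D$ has the form
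\[ E_i^*=\{p\in D:h_i<h_j\text{ for all }j\ne i\},\qquad h_i(p)=c_i\cdot p+\kappa_i,\qquad \sum_ic_i=0 . \]
Its first moments are $M_i^*=\int_{E_i^*}p$. We regard a $q$-tuple $A$ of vectors $A_i=(A_i',A_i^\circ)$ as the matrix with these rows. We put $\langle A,\tilde A\rangle=\sum_iA_i\cdot\tilde A_i$, and let $L$ act on the index $i$.

\begin{lemma}\label{identities}
\begin{enumerate}
\item[(a)] The map $c':\R^n\to X$ is onto. The hyperplanes $\{h_i=h_j\}$ and $\{p^\circ=s\}$ have a common point in $\BB$.
\item[(b)] $n(M^*)'=-Lc'$.
\item[(c)] $n\sum_{i,j}I_{ij}\xi_jM_i^*=m\sum_j\xi_jc_j$ for all $\xi\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the sphere, $\omega$ becomes a multiple of $s-p^\circ$. By \eqref{A2}, the Euclidean Gram matrix of the linear parts of $h_1,\dots,h_{q-1},\omega$ dominates their Gram matrix for \eqref{form}. So these linear parts are independent, and $c'$ is onto. The quadric $W$ becomes $1-a\cdot p$ with $|a|<1$. Its orthogonality to the $h_i$ and to $\omega$ says that they vanish at $a$. This proves (a).

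For the rest, realize $E^*$ as the image of a fixed standard partition of $B$ under the map $\Phi_\theta$ of Appendix A, and vary $\theta$. By \eqref{A3}, each $u\in\R^{n+1}$ gives a variation with
\[ \dot v_i=n\,M_i^*\cdot u,\qquad \dot\kappa_i=c_i\cdot u . \]
If $u$ is orthogonal to the axis of $D$, the volume of the cap is stationary. Then $\dot v=-L\dot\kappa$, which is (b). Differentiating the first identity in \eqref{derivatives} for general $u$ gives (c).
\end{proof}

The last lemma describes $I$ when some phases are very small. Let $J(t)$ be the boundary area of a cap of volume $t$. It vanishes at $t=0$ and $t=|\Sn|$, and is H\"older continuous with exponent $m/n$.

\begin{lemma}\label{small}
There is $C=C(n,q,\sigma)$ such that, for all $v$ and all $j\neq k$,
\begin{align}
|I(v)-\sigma_jJ(|v|)|&\le C\sum_{i\ne j}v_i^{m/n},\label{one}\\
I(v)&\le J(v_j)+C\,(|\Sn|-v_j-v_k)^{m/n}.\label{two}
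\end{align}
\end{lemma}

\begin{proof}
We first show that every standard cell satisfies
\begin{equation}\label{reverse}
\HH^m(\pd E_i^*)\le Cv_i^{m/n}.
\end{equation}
Fix one standard partition of $B$, and let $\Omega$ be its $i$-th cell, a bounded Lipschitz domain. Up to rotation, $E_i^*=\Phi_\theta(\Omega)$ for some $\theta=(y,r)$. Let $\ell$ be the distance from $(y,r)$ to $\Omega\times\{0\}$. A dyadic decomposition, and the lower density bound for $\Omega$, give
\[ \int_{\pd\Omega}(|x-y|^2+r^2)^{-m}\le C\min(\ell^{-1},\ell^{-2})^m,\qquad
\int_{\Omega}(|x-y|^2+r^2)^{-n}\ge C^{-1}\min(\ell^{-1},\ell^{-2})^n . \]
Multiplying by $(2r)^m$ and $(2r)^n$ respectively yields \eqref{reverse}.

The difference $I(v)-\sigma_j\HH^m(\pd D)$ involves only the boundaries of the cells other than $E_j^*$. So \eqref{one} follows from \eqref{reverse}.

For \eqref{two}, put $w=|\Sn|-v_j-v_k$. The wall has area $J(|v|)\le Cw^{m/n}$. By \eqref{reverse}, the same bound holds for each interface other than $\Sigma_{jk}$. Finally, $\Sigma_{jk}$ lies on the boundary of the cap $\{h_j<h_k\}$, whose volume is between $v_j$ and $v_j+w$.
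\end{proof}

\section{Comparison Theorems}\label{comparison}

We now state two comparison theorems. The first involves only moments, and holds for arbitrary measurable partitions.

\begin{theorem}[Moment inequality]\label{moment}
Let $E$ be a measurable partition of a cap $D$ with positive volumes $v$. Let $E^*$ be a standard partition with the same volumes, with associated $c$, $L$ and $M^*$. Put $M_i=\int_{E_i}p$ and $\delta=M-M^*$, so that $\sum_i\delta_i=0$. Then
\begin{equation}\label{momentineq}
n\,\langle L^{-1}\delta,\delta\rangle\le 2\,\langle c,\delta\rangle .
\end{equation}
If equality holds, then $E$ is standard.
\end{theorem}

The second compares energies in all the spherical metrics at once. Let $E$ be a partition of $B$, and let $\mu_E$ be the signed measure on $\overline B$ whose total mass is \eqref{energy}. That is, $\mu_E$ is $\HH^m$ on the interfaces and $\sigma_i\HH^m$ on $\pd^*E_i\cap\pd B$. Identify $\R^n$ with $\R^n\times\{0\}\subset\R^{2n}$, and set
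\[ \OO=\{\Theta=(y,z)\in\R^n\times\R^n:\ z\ne0\}. \]
This set is connected, because $n\ge2$. With $r=|z|$, define on $\OO$
\begin{equation}\label{potentials}
P_E(\Theta)=\int\frac{d\mu_E(x)}{|x-\Theta|^{2m}},\qquad
V_i(\Theta)=\int_{E_i}\frac{dx}{|x-\Theta|^{2n}},\qquad
G_E(\Theta)=\frac{I\big((2r)^nV(\Theta)\big)}{(2r)^m}.
\end{equation}
Then $(2r)^mP_E$ and $(2r)^nV$ are the energy and the volumes of the partition $\Phi_{(y,r)}(E)$ of a cap. So $P_E=G_E$ when $E$ is standard. Since $2m=2n-2$, the function $P_E$ is a Newtonian potential in $\R^{2n}$, and it is harmonic in $\OO$.

\begin{theorem}[Comparison of potentials]\label{potential}
The function $P_E-G_E$ is superharmonic in $\OO$. If $E$ is not standard, it is strictly positive there.
\end{theorem}

\subsection*{A Poincar\'e lemma}

We begin with an inequality for a smoothed partition of $\BB$. Let $h:\R^{n+1}\to X$ be affine, let $\vep>0$, and let $\varrho=e^{-\psi}$ with $\psi$ smooth and convex. At each point define a probability vector $\lambda$ and an inner product $\g$ on $X$ by
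\begin{equation}\label{metric}
\lambda_i=\frac{e^{-h_i/\vep}}{\sum_je^{-h_j/\vep}},\qquad
\g(\xi,\tilde\xi)=\frac{\varrho}{\vep}\,\Cov_\lambda(\xi,\tilde\xi).
\end{equation}
For maps $f,\tilde f:\overline\BB\to X$ put
\[ N(f)=\int_{\Sn}\g(f,f),\qquad \DD(f,\tilde f)=\int_\BB\sum_k\g(\pd_kf,\pd_k\tilde f),\qquad\DD(f)=\DD(f,f). \]

\begin{lemma}\label{poincare}
For every smooth $f:\overline\BB\to X$ we have $\min_{\eta\in X}N(f+\eta)\le\DD(f)$.
\end{lemma}

The curvature condition in Step 1 below is Nakano positivity, used for matrix-valued Brascamp--Lieb inequalities in \cite{CE}. The weight $1-|p|^2$ in Step 2 comes from the Steklov estimates of \cite{XX,LWXZ}.

\begin{proof}
{\it Step 1.} Regard $\g$ as a symmetric operator on $X$, with partial derivatives $\g_k$ and $\g_{kl}$. We claim that for all $\xi^1,\dots,\xi^{n+1}\in X$,
\begin{equation}\label{nakano}
R:=\g^{-1}\Big(\sum_k\g_k\xi^k\Big)\cdot\Big(\sum_l\g_l\xi^l\Big)-\sum_{k,l}\g_{kl}\xi^k\cdot\xi^l\ \ge0 .
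\end{equation}
Multiplying $\g$ by $e^{-\psi}$ replaces $R$ by $e^{-\psi}\big(R+\sum_{k,l}\pd_k\pd_l\psi\;\g(\xi^k,\xi^l)\big)$. The added sum is nonnegative, so we may assume that $\g=\Cov_\lambda$.

Let $\zeta^k=-\pd_kh/\vep$. Write $\Ex$ for the mean under $\lambda$, and use a bar for centering. The derivatives of a covariance are cumulants:
\begin{align*}
\g_k(\xi,\eta)&=\Ex[\bar\zeta^k\bar\xi\bar\eta],\\
\g_{kl}(\xi,\eta)&=\Ex[\bar\zeta^k\bar\zeta^l\bar\xi\bar\eta]-\Ex[\bar\zeta^k\bar\zeta^l]\,\Ex[\bar\xi\bar\eta]
-\Ex[\bar\zeta^k\bar\xi]\,\Ex[\bar\zeta^l\bar\eta]-\Ex[\bar\zeta^k\bar\eta]\,\Ex[\bar\zeta^l\bar\xi].
\end{align*}
So the first term of $R$ is the variance of $\sum_k\bar\zeta^k\bar\xi^k$. It cancels two terms in the second sum, and leaves
\[ R=\sum_{k,l}\Big(\Ex[\bar\zeta^k\bar\zeta^l]\,\Ex[\bar\xi^k\bar\xi^l]+\Ex[\bar\zeta^k\bar\xi^l]\,\Ex[\bar\zeta^l\bar\xi^k]\Big)
=\frac12\sum_{i,j}\lambda_i\lambda_j\Big(\sum_k\big(\bar\zeta^k_i\bar\xi^k_j+\bar\zeta^k_j\bar\xi^k_i\big)\Big)^2\ge 0 . \]

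\medskip
{\it Step 2.} After adding the optimal $\eta$ we have $\int_{\Sn}\g f=0$. The Neumann problem
\[ \sum_k\pd_k(\g\,\pd_kw)=0\ \text{ in }\BB,\qquad \pd_\nu w=f\ \text{ on }\Sn \]
then has a solution, smooth up to the boundary. Let $T_{kl}=\g(\pd_kw,\pd_lw)$. The equation gives $\sum_l\pd_lT_{kl}=\sum_l\g(\pd_k\pd_lw,\pd_lw)$. Differentiate again, and substitute $\Delta w=-\g^{-1}\sum_k\g_k\pd_kw$. The terms which contain both $\g_k$ and second derivatives of $w$ cancel, and we obtain
\[ \sum_{k,l}\pd_k\pd_lT_{kl}=\sum_{k,l}\g(\pd_k\pd_lw,\pd_k\pd_lw)+R\ \ge0, \]
with $\xi^k=\pd_kw$ in \eqref{nakano}. Multiply by $\frac12(1-|p|^2)$ and integrate by parts twice:
\[ 0\le\int_{\Sn}\sum_{k,l}T_{kl}\,p_kp_l-\int_\BB\sum_kT_{kk}=N(f)-\DD(w). \]
Hence $N(f)=\DD(w,f)\le\DD(w)^{1/2}\DD(f)^{1/2}\le N(f)^{1/2}\DD(f)^{1/2}$.
\end{proof}

\subsection*{Proof of the moment inequality}

Fix $D=\{p^\circ>s\}$, $v$ and $E^*$. For a $q$-tuple $A$ of vectors in $\R^{n+1}$ with sum zero, define
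\[ \FF(A)=\max_{\gamma\in X}\Big\{\int_D\min_i(A_i\cdot p+\gamma_i)-\gamma\cdot v\Big\}. \]
The expression in braces is at most $C-\sum_iv_i(\gamma_i-\min_j\gamma_j)$. So the maximum is attained, and $\FF$ is continuous. Every partition $E$ of $D$ with volumes $v$ satisfies
\begin{equation}\label{bathtub}
\langle A,M\rangle\ge\FF(A).
\end{equation}
If equality holds and $\gamma$ is a maximizer, then $A_i\cdot p+\gamma_i$ is the least of the $q$ functions a.e.\ on $E_i$. In particular $\FF(c)=\langle c,M^*\rangle$. Also, $\kappa$ is the only maximizer for $A=c$, since all cells of $E^*$ are adjacent.

We join $c$ to $A$ by a path along which both the Gram matrix and the heights are affine. Put $d=A^\circ-c^\circ$ and
\begin{gather*}
R_t=(1-t)\,c'c'^T+t\,A'A'^T+t(1-t)\,dd^T,\\
A_t'=R_t^{1/2}R_0^{-1/2}c',\qquad A_t^\circ=c^\circ+td .
\end{gather*}
By Lemma~\ref{identities}(a), $R_t$ is positive definite on $X$ for $t<1$. So $A_t$ is smooth on $[0,1)$ and continuous on $[0,1]$, with $A_0=c$ and
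\begin{equation}\label{gram}
A_tA_t^T=(1-t)\,cc^T+t\,AA^T .
\end{equation}
The endpoint $A_1$ differs from $A$ by an orthogonal map in the variable $p'$. Such a map preserves $D$, so $\FF(A_1)=\FF(A)$.

\begin{lemma}\label{convexity}
The function $t\mapsto\FF(A_t)$ is convex on $[0,1]$. It is not affine, unless $AA^T=cc^T$ and $A^\circ=c^\circ$.
\end{lemma}

\begin{proof}
{\it Convexity.} Let
\[ \phi_\vep(\xi)=-\vep\log\sum_ie^{-\xi_i/\vep},\qquad \varrho_\vep=\frac{1}{1+e^{(s-p^\circ)/\vep}},\qquad v^\vep=\frac{v}{|D|}\int_{\Sn}\varrho_\vep . \]
Note that $\varrho_\vep$ is log-concave. Define
\[ \FF_\vep(t)=\max_{\gamma\in X}\Big\{\int_{\Sn}\varrho_\vep\,\phi_\vep(A_tp+\gamma)-\gamma\cdot v^\vep\Big\}. \]
As above, the maximizers $\gamma_\vep(t)$ are bounded uniformly for small $\vep$. Hence $\FF_\vep(t)\to\FF(A_t)$ as $\vep\to0$.

Use the notation \eqref{metric} with $h=A_tp+\gamma_\vep(t)$ and $\varrho=\varrho_\vep$. Then $\nabla\phi_\vep=\lambda$ and $\varrho_\vep\nabla^2\phi_\vep=-\g$. The maximum is thus nondegenerate, $\FF_\vep$ is smooth on $[0,1)$, and
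\[ \FF_\vep''(t)=\int_{\Sn}\varrho_\vep\,\lambda\cdot\ddot A_tp\ -\ \min_{\eta\in X}N(f+\eta),\qquad f(p):=\dot A_tp . \]
Apply the divergence theorem to the first term. The derivative of $\varrho_\vep$ does not contribute, because $\ddot A_t^\circ=0$. By \eqref{gram}, $\ddot A_tA_t^T+A_t\ddot A_t^T=-2\dot A_t\dot A_t^T$. Therefore, with $e_k$ the standard basis,
\[ \int_{\Sn}\varrho_\vep\,\lambda\cdot\ddot A_tp=-\int_\BB\sum_k\g(A_te_k,\ddot A_te_k)=\DD(f). \]
For $\chi\in C_c^\infty(\BB;X)$, Lemma~\ref{poincare} applied to $f+\chi$ now gives
\begin{equation}\label{second}
\FF_\vep''(t)\ge\DD(f)-\DD(f+\chi)=-2\DD(f,\chi)-\DD(\chi).
\end{equation}
Taking $\chi=0$ and letting $\vep\to0$ proves convexity.

\medskip
{\it Strictness.} As $(\vep,t)\to(0,0)$ we have $\gamma_\vep(t)\to\kappa$, by uniqueness of the maximizer for $c$. So the concave functions $\phi_\vep(A_tp+\gamma_\vep(t))$ converge locally uniformly to $\min_ih_i$, where again $h_i=c_i\cdot p+\kappa_i$. Their Hessians converge weakly as measures. The limit is $-c_{ij}\otimes c_{ij}\,|c_{ij}|^{-1}\HH^n$ on each face $\{h_i=h_j=\min_k h_k\}$, and it gives no mass to the plane $\{p^\circ=s\}$. Since $c$ maps onto $X$, it follows that $\DD(f,\chi)$ tends to
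\[ \DD_0(f_0,\chi)=\sum_{i<j}\frac1{|c_{ij}|}\int_{F_{ij}}(\dot A_0)_{ij}\cdot\nabla\chi_{ij}\,d\HH^n ,\qquad f_0(p)=\dot A_0p . \]
Here $F_{ij}$ is the part of the face lying in $\BB\cap\{p^\circ\ge s\}$. In the same way $\DD(\chi)$ has a finite limit, which is quadratic in $\chi$.

Suppose that $\DD_0(f_0,\chi)\ne0$ for some $\chi$. Replace $\chi$ by a small multiple of suitable sign. Then \eqref{second} bounds $\FF_\vep''(t)$ below by a positive constant for all small $\vep$ and $t$. Hence $\FF(A_t)$ is not affine.

Suppose instead that $\DD_0(f_0,\chi)=0$ for all $\chi$. By Lemma~\ref{identities}(a), each $F_{ij}$ has interior points. It also meets $\{p^\circ=s\}$ transversally at points of $\BB$ which lie on no other face. Near an interior point, choose $\chi$ vanishing on $F_{ij}$, with the normal derivative of $\chi_{ij}$ nonnegative and not identically zero. This gives $(\dot A_0)_{ij}\cdot c_{ij}=0$, so $(\dot A_0)_{ij}$ is tangent to the face. Next choose $\chi$ supported near one of the points on $\{p^\circ=s\}$. The divergence theorem on $F_{ij}$ gives $(\dot A_0)^\circ_{ij}=0$.

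The functions $|(A_t)_{ij}|^2$ and $(A_t)^\circ_{ij}$ are affine in $t$, so they are constant. This means that $AA^T=cc^T$ and $A^\circ=c^\circ$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{moment}]
By Lemma~\ref{identities}(b), there is $\tau\in\R^q$ with $M_i^*=-\frac1n(Lc)_i+\tau_ie_{n+1}$. Hence
\[ \Lambda(A):=\langle A,M^*\rangle-\frac1{2n}\langle L(A-c),A-c\rangle
=\tau\cdot A^\circ-\frac1{2n}\langle LA,A\rangle-\frac1{2n}\langle Lc,c\rangle . \]
The right side is an affine function of $(AA^T,A^\circ)$. So $\Lambda(A_t)$ is affine in $t$, and $\Lambda(A_1)=\Lambda(A)$. Taking $\gamma=\kappa$ in the definition of $\FF$, and using dominated convergence, we get
\[ \FF(A_t)\ge\FF(c)+\langle A_t-c,M^*\rangle+o(t)=\Lambda(A_t)+o(t). \]
The convex function $\FF(A_t)-\Lambda(A_t)$ therefore vanishes at $t=0$, and has nonnegative right derivative there. We conclude that $\FF(A)\ge\Lambda(A)$. By Lemma~\ref{convexity}, equality forces $AA^T=cc^T$ and $A^\circ=c^\circ$.

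Now choose $A=c-nL^{-1}\delta$. By \eqref{bathtub},
\[ 0\le\langle A,M\rangle-\Lambda(A)=\langle c,\delta\rangle-\frac n2\langle L^{-1}\delta,\delta\rangle , \]
which is \eqref{momentineq}. In case of equality, $A$ is the image of $c$ under an orthogonal map preserving $D$. Equality also holds in \eqref{bathtub}, so $E$ is the image of $E^*$ under that map.
\end{proof}

\subsection*{Minimizers of $\EE$}

We first translate the moment inequality into a differential inequality.

\begin{lemma}\label{sub}
For every partition $E$ of $B$ we have $\Delta G_E\ge0$ in $\OO$. If equality holds at some point, then $E$ is standard.
\end{lemma}

\begin{proof}
Let $v(\theta)=(2r)^nV$ and $M(\theta)$ be the volumes and moments of $\Phi_\theta(E)$, where $\theta=(y,r)$. By \eqref{A3} and \eqref{A4}, $r\nabla_\theta v_i=nM_i$ and $\Delta_{\rm hyp}v_i=0$. So \eqref{A5} gives
\begin{equation}\label{laplacian}
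(2r)^mr^2\,\Delta G_E=n^2\sum_{i,j}I_{ij}(v)\,M_i\cdot M_j+m\,I(v).
\end{equation}
Fix $\theta$, and choose a standard partition of $B$ whose image under $\Phi_\theta$ has the same volumes $v$. For this partition $G$ equals $P$, which is harmonic. Hence the right side of \eqref{laplacian} vanishes when $M$ is replaced by $M^*$. Subtract, and use Lemma~\ref{identities}(c) and \eqref{derivatives}:
\[ (2r)^mr^2\,\Delta G_E=n^2\sum_{i,j}I_{ij}\,(2M_i^*+\delta_i)\cdot\delta_j
=mn\,\big(2\langle c,\delta\rangle-n\langle L^{-1}\delta,\delta\rangle\big). \]
Theorem~\ref{moment} completes the proof.
\end{proof}

To apply the minimum principle we must control $G_E$ as $z\to0$. The metrics then magnify a tiny region, and all but at most two phases become vanishingly small. Call $E$ {\it polyhedral} if its interfaces lie in finitely many hyperplanes.

\begin{lemma}\label{polyhedral}
If $E$ is polyhedral, then $G_E\le P_E$ in $\OO$.
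\end{lemma}

\begin{proof}
Constants in this proof may depend on $E$. Let $\Pi_1,\dots,\Pi_K$ be distinct hyperplanes, each meeting $B$, which contain the closure $\Sigma$ of the union of the interfaces. Let $S$ be the closure of the union of the sets $\Pi_a\cap\pd B$ and $\Pi_a\cap\Pi_b\cap\{|x|<2\}$, $a\ne b$. It is a finite union of spheres and disks of dimension $n-2$. Put $d(\Theta)=\min(1,\dist(\Theta,S))$.

By transversality there is $c_1\in(0,1)$ with the following property. For $x_0\in\Pi_a\cap\overline B$, the open ball of $\R^n$ with center $x_0$ and radius $c_1d(x_0)$ lies in $B$ and meets no other $\Pi_b$. We claim that
\begin{equation}\label{nearbound}
G_E\le P_E+C\,d^{-m}\qquad\text{in }\OO .
\end{equation}
We use the following elementary bounds for $\ell>0$. The integral of $|x-\Theta|^{-2n}$ over $\R^n\cap\{|x-\Theta|\ge\ell\}$ is at most $C\ell^{-n}$. The integral of $|x-\Theta|^{-2m}$ over the part of $\pd B\cup\bigcup_a\Pi_a$ where $|x-\Theta|\ge\ell$ is at most $C\ell^{-m}$. Set $\ell=c_1d(\Theta)/4$.

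Case 1: $\dist(\Theta,\Sigma)\ge\ell$. The convex set $B\cap\{|x-\Theta|<\ell\}$ lies in a single cell $E_j$; if it is empty, take any $j$. Thus $V_i\le C\ell^{-n}$ for $i\ne j$. By \eqref{one} and the bounds above, both $G_E$ and $P_E$ differ from $\sigma_j\int_{\pd B}|x-\Theta|^{-2m}$ by at most $C\ell^{-m}$.

Case 2: some $x_0\in\Sigma\cap\Pi_a$ has $|x_0-\Theta|<\ell$. Then $d(x_0)\ge d(\Theta)/2$. So the ball with center $x_0$ and radius $2\ell$ lies in $B$, and $\Pi_a$ cuts it into halves belonging to two cells $E_j$ and $E_k$. Outside this ball $|x-\Theta|\ge\ell$, and its complement has spherical volume at most $C(r/\ell)^n$. Therefore $|\Sn|-v_j-v_k\le C(r/\ell)^n$. Moreover $v_j$ differs by at most this amount from the volume of a cap bounded by $\Phi_\theta(\Pi_a)$. By \eqref{two} and the H\"older continuity of $J$,
\[ G_E\le\int_{\Pi_a}|x-\Theta|^{-2m}+C\ell^{-m}\le P_E+C\ell^{-m}. \]
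This proves \eqref{nearbound}.

Now consider the positive harmonic functions on $\OO$
\[ Z_0(\Theta)=\int_{\R^n}\frac{e^{-|x|^2}\,dx}{|x-\Theta|^{2m}},\qquad Z_1(\Theta)=\int_S\frac{d\HH^{n-2}(x)}{|x-\Theta|^{2m}} . \]
Since $2m\ge n$, Fatou's lemma shows that $Z_0\to+\infty$ at every point of $\{z=0\}$. Near $S$ we have $Z_1\ge C^{-1}d^{-n}$, which dominates $d^{-m}$. So for every $\vep>0$, the superharmonic function
\[ P_E-G_E+\vep(Z_0+Z_1) \]
tends to $+\infty$ at every point of $\pd\OO$. As $|\Theta|\to\infty$ we have $P_E\to0$, and also $G_E\to0$ by \eqref{one}. The minimum principle shows that this function is nonnegative. Let $\vep\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{potential}]
Superharmonicity follows from Lemma~\ref{sub}. We use the density theorem of Braides, Conti and Garroni \cite{BCG}. It states that a partition of a bounded Lipschitz domain into finitely many sets of finite perimeter is the $L^1$ limit of polyhedral partitions, with convergence of the total interfacial area.

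Let $E^k\to E$ be such a sequence. By lower semicontinuity, the perimeter of each cell in $B$ converges. Hence the perimeter measures converge when tested against bounded continuous functions, and the traces converge in $L^1(\pd B)$ \cite[Proposition 3.15 and Theorem 3.88]{AFP}. So $P_{E^k}\to P_E$ and $G_{E^k}\to G_E$ pointwise in $\OO$, and Lemma~\ref{polyhedral} gives $P_E-G_E\ge0$.

If $P_E-G_E$ vanishes at one point, it vanishes identically, by the strong minimum principle. Then $\Delta G_E=0$, and $E$ is standard by Lemma~\ref{sub}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{cap}]
Existence and uniqueness of the standard partition are in Lemma~\ref{concave}. Every cap is, up to rotation, $\Phi_{(0,r)}(B)$ for some $r>0$. Apply Theorem~\ref{potential} at a point $(0,z)$ with $|z|=r$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{ball}]
Existence and uniqueness of the standard partition are again in Lemma~\ref{concave}. Fix $\Theta_0=(y_0,0)$ with $|y_0|>1$. An inversion maps $B$ with the metric $|x-y_0|^{-4}|dx|^2$ isometrically onto a Euclidean ball. The theorem is invariant under scaling, so we may prove it for this metric. The energy and the volumes of $E$ are then $P_E(\Theta_0)$ and $V(\Theta_0)$.

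Let $E$ be a partition which is not standard. Let $E^*$ be a standard partition whose volumes satisfy $V^*(\Theta_0)=V(\Theta_0)$. The vectors $V(\Theta)$ and $V^*(\Theta)$ have the same sum for every $\Theta$. Integrate the pressure formula \eqref{derivatives} along the segment between them, and use Lemma~\ref{curvature}. The powers of $r$ cancel, and we get
\[ |G_E-G_{E^*}|\le C\,\Big(\min_i\min(V_i,V_i^*)\Big)^{-1/n}\,|V-V^*|\longrightarrow0\qquad\text{as }\Theta\to\Theta_0\text{ in }\OO . \]
Since $G_{E^*}=P_{E^*}$, it follows that
\begin{equation}\label{limit}
P_E(\Theta)-G_E(\Theta)\longrightarrow P_E(\Theta_0)-P_{E^*}(\Theta_0).
\end{equation}

It remains to see that this limit is positive. Take a ball $\mathcal B\subset\R^{2n}$ centered at $\Theta_0$. By Theorem~\ref{potential}, there is a continuous function $\varphi\not\equiv0$ on $\pd\mathcal B$, supported in $\OO$, with $0\le\varphi\le P_E-G_E$. Extend it harmonically to $\mathcal B$.

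The function $P_E-G_E-\varphi+\vep Z_0$ is superharmonic in $\mathcal B\cap\OO$. It is nonnegative on $\pd\mathcal B\cap\OO$, and tends to $+\infty$ on $\{z=0\}$. So it is nonnegative, and letting $\vep\to0$ gives $P_E-G_E\ge\varphi$ in $\mathcal B\cap\OO$. The limit in \eqref{limit} is thus at least $\varphi(\Theta_0)>0$.
\end{proof}

\begin{remark}\rm
Take $\sigma=0$, and add to \eqref{energy} the long range term
\[ \sum_{i,j}\frac{\gamma_{ij}}{2}\int_{E_i}\int_{E_j}G_B(x,y)\,dx\,dy, \]
where $G_B$ is the Neumann Green's function of $B$. For $q=3$ this is the triblock energy of \cite{ABLW}, posed in a ball. The new term is bounded by $C|\gamma|$. By compactness in $BV$ and Theorem~\ref{ball}, global minimizers converge in $L^1$ as $\gamma\to0$, up to orthogonal maps, to the standard partition.
\end{remark}

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

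\vskip 1cm
\noindent{\Large\bf Appendix A}
\vspace{0.5cm}

We collect the formulas for stereographic projection used above. For $\theta=(y,r)\in\R^n\times(0,\infty)$ put
\begin{equation}\label{A1}
U_\theta(x)=\frac{|x-y|^2+r^2}{2r},\qquad
\Phi_\theta(x)=\frac{\big(2r(x-y),\ |x-y|^2-r^2\big)}{|x-y|^2+r^2}.
\end{equation}
Then $\Phi_\theta$ is an isometry from the metric $U_\theta^{-2}|dx|^2$ onto $\Sn$ minus a point. Every M\"obius map from $\R^n\cup\{\infty\}$ to $\Sn$ is some $\Phi_\theta$ followed by an orthogonal map.

{\em Quadrics and affine functions.} Expanding a quadric $Q$ about $y$ shows that $Q/U_\theta=c\cdot\Phi_\theta+\kappa$, where
\begin{equation}\label{A2}
\kappa=\frac{Q(y)}r+\frac{\alpha r}2=-[Q,U_\theta],\qquad
c=\Big(\nabla Q(y),\ \frac{\alpha r}2-\frac{Q(y)}r\Big),\qquad
[Q,Q]=|c|^2-\kappa^2 .
\end{equation}
Differentiating \eqref{A1} and \eqref{A2}, with $Q$ and $x$ fixed, gives
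\begin{equation}\label{A3}
r\nabla_\theta\,\kappa=c,\qquad r\nabla_\theta\,U_\theta^{-n}=n\,U_\theta^{-n}\,\Phi_\theta .
\end{equation}

{\em The two Laplacians.} Let $\Delta_{\rm hyp}=r^2(\Delta_y+\pd_r^2)-m\,r\pd_r$ be the Laplacian of the hyperbolic upper half-space. For fixed $x$, the function $U_\theta(x)^{-n}$ is its Poisson kernel, so
\begin{equation}\label{A4}
\Delta_{\rm hyp}\,U_\theta^{-n}=0 .
\end{equation}
On functions of $(y,|z|)$, the Laplacian of $\R^{2n}$ is $\Delta_y+\pd_r^2+\frac mr\pd_r$. Hence, for any smooth $f(y,r)$,
\begin{equation}\label{A5}
\Delta\big(r^{-m}f\big)=r^{-m-2}\big(\Delta_{\rm hyp}f+mf\big).
\end{equation}

\end{document}
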